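\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{algorithm}[thm]{Algorithm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}

\title[Set intersection: How many projections are needed]{Set intersection problems: How many projections are needed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to logarithmic factors, the number of projections needed to find an $\epsilon$-approximate common point of many closed convex sets. For $r$ sets in $\R^n$, the high accuracy guarantees of cutting plane and random sampling methods call for order $n$ projections onto each set. We give a randomized algorithm that needs only about $\sqrt n\log(1/\epsilon)$ projections per set, plus a polynomial number that does not depend on $r$. It also solves the best approximation problem and treats sets with empty intersection. Next, we prove a matching lower bound for all randomized algorithms. Together with known algorithms for low and for very high accuracy, this shows that the complexity is $r\min\{\epsilon^{-2/3},\sqrt n\log(1/\epsilon),n\}$, up to powers of $\log(rn)$, once $r$ exceeds a fixed polynomial in $n$ and $\log(1/\epsilon)$.
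\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K_1,\dots,K_r$ be closed convex sets in $\R^n$ whose intersection $K$ meets the closed unit ball $\B$. Given $\epsilon>0$, the approximate \emph{Set Intersection Problem} (SIP) is:
\begin{equation}\label{eq:SIP}
\text{Find }x\in\R^n\text{ such that }d(x,K_i)\le\epsilon\text{ for }i=1,\dots,r.
\end{equation}
The sets are known only through their projections. An algorithm repeatedly chooses an index $i$ and a point $x\in\R^n$, and receives $P_{K_i}(x)$. Let $\mathcal N(n,r,\epsilon)$ be the least number of projections with which a randomized algorithm can solve every instance of \eqref{eq:SIP} with probability at least $2/3$. We call $r$ projections, one onto each set, a \emph{sweep}.

Alternating projections and related methods, surveyed in \cite{BB96}, can need very many sweeps. Pang \cite{Pan15} accelerated them by keeping the supporting halfspaces that the projections produce and projecting onto their intersection. He proved multiple-step superlinear convergence under a transversality condition, and he discussed heuristics for deciding which sets deserve to be projected onto. His rate is asymptotic, and it does not say how many projections an algorithm that makes the best use of its information would need. That is the question we answer, in the case where there are many sets.

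Three worst case upper bounds are known. Cutting plane methods such as \cite{Vai96} stop after $O(n\log(n/\epsilon))$ cuts, and finding one cut can cost a sweep. Clarkson's sampling method \cite{Cla95} brings the number of sweeps down to $O(n)$, at the price of solving subproblems that involve few sets. For low accuracy, Carmon, Jambulapati, Jin and Sidford \cite{CJJS21} showed that the maximum of $r$ Lipschitz convex functions can be minimized with $r\epsilon^{-2/3}+\epsilon^{-8/3}$ evaluations of values and subgradients, up to logarithmic factors. They also proved that the first term is optimal when the dimension is large enough.

We know of no earlier method that has polylogarithmic dependence on $1/\epsilon$ and uses fewer than order $n$ sweeps. Interior point methods suggest that $\sqrt n$ might be possible. The method of Lee and Sidford \cite{LS14} attains this number of iterations for explicitly given linear programs. The universal barrier \cite{NN94} and the entropic barrier \cite{BE19} attain it for any convex body. However, evaluating such a barrier for $K$ by the known methods queries every set polynomially many times in each iteration.

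Our idea is to build the barrier from a random sample of about $\sqrt r$ sets only, and to impose the other sets as plain constraints. The resulting path still takes about $\sqrt n\log(1/\epsilon)$ short steps. At each point of the path, the entropic barrier supplies a log-concave probability measure with two properties. A set whose boundary can be reached in the next step excludes a constant fraction of the measure, so a few random test points expose it. On the other hand, the test points lie in all the sampled sets, so they lie in almost all the sets. A few sweeps therefore produce a short list that contains every set needed for the next step.

\subsection{Contributions of this paper}

Our main result is the following.

\begin{thm}\label{thm:main}
(Complexity of the SIP) There are absolute constants $c_0,c_1>0$ with the following property. Suppose $r\ge2$, $\log(rn)\le c_0n$ and $0<\epsilon\le c_0$, and let
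\[
\omega:=\min\big\{\epsilon^{-2/3},\ \sqrt n\log(1/\epsilon),\ n\big\}.
\]
Then
\[
\frac{c_0\,r\omega}{\log^{3/2}(rn)}\ \le\ \mathcal N(n,r,\epsilon)\ \le\ c_1r\omega\log^{c_1}(rn)+\big(n\log(1/\epsilon)\big)^{c_1}.
\]
\end{thm}

For example, if $\epsilon=1/n$ and $r$ is a large fixed power of $n$, then the number of sweeps needed is $\sqrt n$, up to logarithmic factors.

Section \ref{sec:upper} contains the new algorithm. Theorem \ref{thm:upper} shows that it minimizes the maximum of $r$ bounded convex functions with $O(r\sqrt nL\log(nL))+\poly(n,L)$ function evaluations, where $L=\log(n/\epsilon)$. This covers the SIP, the best approximation problem and the case of an empty intersection (Corollary \ref{cor:sets}). The algorithm combines Clarkson's sampling idea with the entropic barrier, which was implemented by random sampling in \cite{AH16}, building on \cite{KV06}. Path following with a barrier for only part of a problem appears in \cite{TKC14}.

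Section \ref{sec:lower} contains the lower bound (Theorem \ref{thm:lower}). It uses a chain of hidden directions as in \cite{Nem94}, a ``wall'' in the spirit of \cite{BJLLS19}, and the device of hiding the links of a chain among many components \cite{WS16,CJJS21}. The new construction withstands projection queries in the given dimension $n$ and produces the factor $\log(1/\epsilon)$.

In Section \ref{sec:main}, we deduce Theorem \ref{thm:main}. The upper bounds corresponding to the first and third terms of $\omega$ are due to \cite{CJJS21} and \cite{Cla95}.

\subsection{Notation}

The closed ball of center $x$ and radius $\rho$ is $\B_\rho(x)$, and $N_C(x)$ is the normal cone of $C$ at $x$. Logarithms are natural. We write $\poly(\cdot)$ for a quantity bounded by a fixed polynomial in its arguments. Arithmetic on real numbers is exact.

\section{Some useful results}

We collect the known facts on log-concave measures that we need. Let $G\subset\R^d$ be a convex body. For $\theta\in\R^d$, the \emph{exponential measure} $\nu_\theta$ is the probability measure on $G$ with density proportional to $e^{\ip\theta z}$. Denote its mean by $m(\theta)$ and its covariance by $\Sigma(\theta)$, and let
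\[
\|z\|_\theta:=\ip z{\Sigma(\theta)^{-1}z}^{1/2}\quad\text{and}\quad\|h\|^*_\theta:=\ip h{\Sigma(\theta)h}^{1/2}.
\]

\begin{thm}\label{thm:exp}
(Properties of exponential measures) For all $\theta\in\R^d$:
\begin{enumerate}
\item If $\delta:=\|h\|^*_\theta<1$, then $(1-\delta)^2\Sigma(\theta)\preceq\Sigma(\theta+h)\preceq(1-\delta)^{-2}\Sigma(\theta)$, and
\[
\|m(\theta+h)-m(\theta)-\Sigma(\theta)h\|_\theta\le\delta^2/(1-\delta).
\]
\item $\|\theta\|^*_\theta\le\sqrt d$.
\item $\ip\theta{z-m(\theta)}\le d$ for all $z\in G$.
\item If $\|z-m(\theta)\|_\theta\le\delta$ and $u\ne0$, then $\nu_\theta\{y\mid\ip u{y-z}>0\}\ge1/e-\delta$.
\item $\|z-m(0)\|_0\le d+1$ for all $z\in G$.
\end{enumerate}
\end{thm}

\begin{proof}
The function $\theta\mapsto\log\int_Ge^{\ip\theta z}dz$ has gradient $m$ and Hessian $\Sigma$, and it is self-concordant \cite{BE19}. Statement (1) is the standard consequence of this \cite{NN94}. Statement (2) is the variance bound for the information content of a log-concave density \cite{FMW16,Che23}. By (2), the derivative of $\tau\mapsto\ip\theta{m(\tau\theta)}$ is at most $d/\tau^2$. This function tends to $\max_G\ip\theta\cdot$, so integrating over $[1,\infty)$ gives (3).

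A real log-concave random variable of variance $1$ exceeds its mean with probability at least $1/e$, and its density is at most $1$ \cite[Section 5]{LV07}. This gives (4). Statement (5) is \cite[Theorem 4.1]{KLS95}.
\end{proof}

\begin{thm}\label{thm:mem}
(Computing with membership tests) Suppose that $G$ is given by a membership oracle, and that $\B_{1/2}(a)\subset G\subset\B_2(a)$ for a known point $a$ with $\|a\|\le2$. Let $\zeta,\xi\in(0,1)$ and $\delta>0$.
\begin{enumerate}
\item One can draw a point whose law is within total variation distance $\zeta$ of $\nu_\theta$ at cost $\poly(d,\log(2+\|\theta\|),1/\zeta)$.
\item At cost $\poly(d,\log(2+\|\theta\|),1/\zeta,1/\xi)$, one can find $\hat m$ and $\hat\Sigma$ such that, with probability at least $1-\zeta$,
\begin{equation}\label{eq:est}
\|\hat m-m(\theta)\|_\theta\le\xi\quad\text{and}\quad(1+\xi)^{-2}\Sigma(\theta)\preceq\hat\Sigma\preceq(1+\xi)^2\Sigma(\theta).
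\end{equation}
\item Let $q$ be a convex quadratic function with coefficients bounded by $M$. At cost $\poly(d,\log(2+M/\delta),1/\zeta)$, one can find $z\in G$ such that $q(z)\le\min_Gq+\delta$ with probability at least $1-\zeta$.
\end{enumerate}
Here the cost counts both oracle calls and arithmetic operations.
\end{thm}

\begin{proof}
For (1), see \cite{KV06,LV06,LV07}, and for (3), see \cite{GLS88,LV06}. In coordinates where $\nu_\theta$ has mean $0$ and covariance $I$, the fourth moments of the coordinates are bounded by an absolute constant \cite[Section 5]{LV07}. By Chebyshev's inequality, the empirical mean and covariance of $\poly(d,1/\zeta,1/\xi)$ independent samples satisfy \eqref{eq:est} with probability at least $1-\zeta/2$. So (2) follows from (1).
\end{proof}

\section{\label{sec:upper}Upper bounds for the Set Intersection Problem}

In this section, we describe Algorithm \ref{alg:main} and bound the number of evaluations it makes (Theorem \ref{thm:upper}). We work with the more general problem
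\begin{equation}\label{eq:minimax}
f^*:=\min_{x\in\B}\max_{1\le i\le r}f_i(x),
\end{equation}
where each $f_i:\B\to[0,1]$ is continuous and convex. An \emph{$\epsilon$-minimizer} is a point $x\in\B$ with $\max_if_i(x)\le f^*+\epsilon$. We assume $0<\epsilon\le1/10$ and put $L:=\log(n/\epsilon)$.

Let $d:=n+1$, and write points of $\R^d$ as $z=(x,s)$. Define
\[
E_0:=\B\times[0,2],\qquad E_i:=\{(x,s)\in E_0\mid f_i(x)\le s\},\qquad E:=\bigcap_{i=1}^rE_i.
\]
For a set $J$ of indices, let $E_J:=E_0\cap\bigcap_{i\in J}E_i$. With $c:=(0,\dots,0,1)$, problem \eqref{eq:minimax} is to minimize $\ip c\cdot$ over $E$. One evaluation of $f_i$ decides membership in $E_i$. With $a:=\frac32c$, we have
\begin{equation}\label{eq:sandwich}
\B_{1/2}(a)\subset\B\times[1,2]\subset E\subset E_0\subset\B_2(a),
\end{equation}
so Theorem \ref{thm:mem} applies to every $E_J$. The diameter of $E_0$ is less than $3$.

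Our first lemma says that a random point in the sampled sets lies in almost all the sets. It plays the role of the sampling lemma in \cite{Cla95}, and its proof is the change of measure argument of \cite{McA99}. It is important that the bound holds for all $\theta$ at once, since $\theta$ will depend on the sample.

\begin{lem}\label{lem:few}
(Few violated sets) Let $R$ be the set of values of $\lceil\sqrt r\rceil$ independent uniform draws from $\{1,\dots,r\}$. Let $V(z)$ be the number of indices $i$ with $z\notin E_i$. With probability at least $0.9$, the following holds. For every convex body $G$ with $E\subset G\subset E_R$ and every $\theta\in\R^d$, the exponential measure on $G$ satisfies
\begin{equation}\label{eq:few}
\int V\,d\nu_\theta\le\sqrt r\,\big[4+d\log(1+3\|\theta\|)\big].
\end{equation}
\end{lem}

\begin{proof}
A fixed $z\in E_0$ lies in $E_R$ with probability $(1-V(z)/r)^{\lceil\sqrt r\rceil}\le e^{-V(z)/\sqrt r}$. By Fubini's theorem and Markov's inequality,
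\begin{equation}\label{eq:markov}
\int_{E_R}e^{V(z)/\sqrt r}dz\le10\vol(E_0)
\end{equation}
with probability at least $0.9$. Assume \eqref{eq:markov}.

Let $z^*$ maximize $\ip\theta\cdot$ over $G$, and let $\tau:=1/(1+3\|\theta\|)$. On the subset $z^*+\tau(G-z^*)$ of $G$, we have $\ip\theta z\ge\ip\theta{z^*}-1$. By \eqref{eq:sandwich}, this subset has volume at least $\tau^d\vol(E_0)/2$. So the density of $\nu_\theta$ is at most $2e\tau^{-d}/\vol(E_0)$, and
\[
\int e^{V/\sqrt r}d\nu_\theta\le20e\,\tau^{-d}\le e^4\tau^{-d}.
\]
Jensen's inequality gives \eqref{eq:few}.
\end{proof}

We now state the algorithm. Its parameters are
\[
\beta:=\frac1{200},\qquad\xi:=\frac\beta{10},\qquad\eta:=\frac\beta{\sqrt d},\qquad t_j:=\beta(1+\eta)^j.
\]
Let $T$ be the first index with $t_T\ge4d/\epsilon$, and let $\zeta:=1/(50T)$ and $\ell:=\lceil3\log(d/\zeta)\rceil$. Then $T=O(\sqrt nL)$ and $\ell=O(\log(nL))$.

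\begin{algorithm}\label{alg:main}
(Sampled barrier algorithm) Find an $\epsilon$-minimizer of \eqref{eq:minimax}.

\textbf{Step 0:} Draw $R$ as in Lemma \ref{lem:few}. All exponential measures below are taken on $E_R$. Set $\theta_0=0$ and $j=0$.

\textbf{Step 1:} Compute $\hat m$ and $\hat\Sigma$ satisfying \eqref{eq:est} for $\theta=\theta_j$, and define
\[
q_j(z):=\ip{\theta_j+t_{j+1}c}z+\tfrac12\ip{z-\hat m}{\hat\Sigma^{-1}(z-\hat m)}.
\]

\textbf{Step 2:} Draw $\ell$ new independent test points from $\nu_{\theta_j}$, and check each of them against all of $E_1,\dots,E_r$. Let $J_j$ be the set of indices $i$ such that some test point lies outside $E_i$.

\textbf{Step 3:} Find $\tilde z_{j+1}\in E_{J_j}$ that minimizes $q_j$ over $E_{J_j}$ to within $(\xi\epsilon)^2/2$. Let
\[
\theta_{j+1}:=\theta_j+\hat\Sigma^{-1}(\tilde z_{j+1}-\hat m).
\]

\textbf{Step 4:} Increase $j$ by $1$. If $j<T$, return to Step 1. Otherwise write $\tilde z_T=(\tilde x,\tilde s)$ and output $(1-\epsilon/4)\tilde x$.
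\end{algorithm}

Steps 1 to 3 are carried out with Theorem \ref{thm:mem}, allowing a failure probability of $\zeta$ in each. In Step 2, this means that the test points can be coupled to agree with exact independent samples, except with probability $\zeta$. Step 2 is the only one that involves all $r$ sets. Step 3 is a projection, in the metric $\hat\Sigma^{-1}$, onto the intersection of the few sets that Step 2 selects.

The algorithm maintains the following property.

\begin{defn}
(Centered pair) The pair $(\theta,t)$, where $t>0$, is \emph{centered at} $z\in E$ if there is a $\bar\theta\in\R^d$ such that
\[
-(\bar\theta+tc)\in N_E(z),\qquad\|z-m(\theta)\|_\theta\le\beta,\qquad\|\theta-\bar\theta\|^*_\theta\le\beta.
\]
\end{defn}

\begin{lem}\label{lem:step}
(One iteration) Suppose $(\theta,t)$ is centered at $z$, and \eqref{eq:est} holds. Write $|y|:=\ip y{\hat\Sigma^{-1}y}^{1/2}$ and $t^+:=(1+\eta)t$. Let $z^+$ be the minimizer over the whole intersection $E$ of
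\[
q(y):=\ip{\theta+t^+c}y+\tfrac12|y-\hat m|^2.
\]
Then:
\begin{enumerate}
\item $\|z^+-m(\theta)\|_\theta\le7\beta$.
\item There is a set $I$ of at most $d$ indices such that $\nu_\theta(E_i)\le0.7$ for all $i\in I$, and $z^+$ minimizes $q$ over $E_J$ whenever $J\supset I$.
\item If $|\tilde z-z^+|\le\xi$ and $h:=\hat\Sigma^{-1}(\tilde z-\hat m)$, then $\|h\|^*_\theta\le7\beta$, and $(\theta+h,t^+)$ is centered at $z^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $m=m(\theta)$, $\Sigma=\Sigma(\theta)$ and $|b|^*:=\ip b{\hat\Sigma b}^{1/2}$. By \eqref{eq:est}, the norms $|\cdot|$ and $|\cdot|^*$ agree with $\|\cdot\|_\theta$ and $\|\cdot\|^*_\theta$ up to the factor $1+\xi$.

\textbf{Statement (1):} We have $\theta+t^+c=g+b$, where
\[
g:=(1+\eta)(\bar\theta+tc)\quad\text{and}\quad b:=(1+\eta)(\theta-\bar\theta)-\eta\theta.
\]
By Theorem \ref{thm:exp}(2), $\|b\|^*_\theta\le(1+\eta)\beta+\eta\sqrt d=(2+\eta)\beta$. Let $w:=\hat m-\hat\Sigma b$. Up to an additive constant, $q(y)=\ip gy+\frac12|y-w|^2$. Since $-g\in N_E(z)$, we have $\ip g{z^+}\ge\ip gz$. Together with $q(z^+)\le q(z)$, this gives $|z^+-w|\le|z-w|$. Hence
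\begin{equation}\label{eq:short}
|z^+-\hat m|\le|z-\hat m|+2|b|^*\le(1+\xi)\big[\beta+\xi+2(2+\eta)\beta\big]\le6\beta.
\end{equation}
So $\|z^+-m\|_\theta\le6\beta(1+\xi)+\xi\le7\beta$.

\textbf{Statement (2):} Since $E$ has nonempty interior, \cite[Corollary 23.8.1]{Roc70} gives
\[
-\nabla q(z^+)\in N_E(z^+)=\sum_{i=1}^rN_{E_i}(z^+).
\]
By Carath\'eodory's theorem for cones, $-\nabla q(z^+)=\sum_{i\in I}u_i$, where $I$ has at most $d$ elements and $0\ne u_i\in N_{E_i}(z^+)$. If $J\supset I$, then $-\nabla q(z^+)\in N_{E_J}(z^+)$, so $z^+$ minimizes $q$ over $E_J$. For $i\in I$, the set $E_i$ misses the halfspace $\{y\mid\ip{u_i}{y-z^+}>0\}$. By Statement (1) and Theorem \ref{thm:exp}(4), this halfspace has measure at least $1/e-7\beta>0.3$.

\textbf{Statement (3):} By \eqref{eq:short}, $\|h\|^*_\theta\le(1+\xi)(6\beta+\xi)\le7\beta$. Let $\bar\theta^+:=\theta+\hat\Sigma^{-1}(z^+-\hat m)$. Then
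\[
-(\bar\theta^++t^+c)=-\nabla q(z^+)\in N_E(z^+),
\]
and $\|\theta+h-\bar\theta^+\|^*_\theta\le(1+\xi)\xi\le\beta/2$. Next, since $\hat\Sigma h=\tilde z-\hat m$,
\[
m(\theta+h)-z^+=\big[m(\theta+h)-m-\Sigma h\big]+(\Sigma-\hat\Sigma)h+(m-\hat m)+(\tilde z-z^+).
\]
Theorem \ref{thm:exp}(1) and \eqref{eq:est} therefore give
\[
\|m(\theta+h)-z^+\|_\theta\le\frac{49\beta^2}{1-7\beta}+3\xi\cdot7\beta+\xi+(1+\xi)\xi\le\frac\beta2.
\]
Passing from the norms at $\theta$ to those at $\theta+h$ costs a factor of at most $1/(1-7\beta)<2$. So $(\theta+h,t^+)$ is centered at $z^+$.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:upper}
(Complexity of Algorithm \ref{alg:main}) With probability at least $0.8$, Algorithm \ref{alg:main} returns an $\epsilon$-minimizer of \eqref{eq:minimax} after
\begin{equation}\label{eq:upper}
O\big(r\sqrt n\,L\log(nL)\big)+\poly(n,L)
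\end{equation}
evaluations of the functions $f_i$ and $r\poly(n,L)$ arithmetic operations.
\end{thm}

\begin{proof}
We assume that $R$ satisfies the conclusion of Lemma \ref{lem:few}.

\textbf{\underline{Step 1: The start.}} Each vertical fiber of $E_R$ is an interval $[s,2]$ with $s\ge0$, so its midpoint is at least $1$. Hence the centroid $z_0:=m(0)$ lies in $\B\times[1,2]\subset E$. The last coordinate has variance at most $1$, so $\|t_0c\|^*_0\le\beta$. Taking $\bar\theta=-t_0c$, we see that $(\theta_0,t_0)$ is centered at $z_0$.

By \eqref{eq:sandwich}, $E_R$ has width at least $1$ in every direction. Theorem \ref{thm:exp}(5) then gives the case $j=0$ of
\begin{equation}\label{eq:cov}
\Sigma(\theta_j)\succeq2^{-j}(2d+2)^{-2}I.
\end{equation}

\textbf{\underline{Step 2: The induction.}} Suppose that $j<T$, that $(\theta_j,t_j)$ is centered at $z_j$, and that \eqref{eq:cov} holds. By \eqref{eq:cov} and Theorem \ref{thm:exp}(2), we have $\log(2+\|\theta_j\|)=O(T)$. If \eqref{eq:est} holds, the coefficients of $q_j$ are likewise bounded by $e^{O(T)}$. Let $z_{j+1}$ be the minimizer of $q_j$ over $E$, and let $I$ be as in Lemma \ref{lem:step}(2). Both are determined before the test points are drawn.

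Given the past, each of the following five failures has probability at most $\zeta$.
\begin{enumerate}
\item The estimates do not satisfy \eqref{eq:est}.
\item The test points differ from the exact samples they are coupled with.
\item The estimates satisfy \eqref{eq:est}, but some $E_i$ with $i\in I$ contains all the exact samples. This has probability at most $d\cdot0.7^\ell\le\zeta$.
\item The exact samples violate more than $\zeta^{-1}\ell\sqrt r\,[4+d\log(1+3\|\theta_j\|)]$ sets. Here we use \eqref{eq:few} and Markov's inequality.
\item The minimization of $q_j$ over $E_{J_j}$ fails.
\end{enumerate}
Suppose none of them occurs. Then $J_j\supset I$, so $z_{j+1}$ minimizes $q_j$ over $E_{J_j}$. Strong convexity gives, in the norm of Lemma \ref{lem:step},
\begin{equation}\label{eq:close}
|\tilde z_{j+1}-z_{j+1}|\le\xi\epsilon.
\end{equation}
By Lemma \ref{lem:step}(3), $(\theta_{j+1},t_{j+1})$ is centered at $z_{j+1}$. Since $(1-7\beta)^2\ge\frac12$, Theorem \ref{thm:exp}(1) gives \eqref{eq:cov} for $j+1$. Including the choice of $R$, the total probability of failure is at most $0.1+5T\zeta=0.2$.

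\textbf{\underline{Step 3: The output.}} Let $\theta=\theta_T$, and let $\bar\theta$ be the vector in the definition of a centered pair. By Theorem \ref{thm:exp}(1), $\|m(\bar\theta)-z_T\|_\theta\le3\beta$, and so $\|m(\bar\theta)-z_T\|_{\bar\theta}\le1$. If $z^*$ minimizes $\ip c\cdot$ over $E$, then Theorem \ref{thm:exp}(2) and (3) give
\begin{align*}
t_T\ip c{z_T-z^*}\le\ip{\bar\theta}{z^*-z_T}&=\ip{\bar\theta}{z^*-m(\bar\theta)}+\ip{\bar\theta}{m(\bar\theta)-z_T}\\
&\le d+\sqrt d.
\end{align*}
Thus $\ip c{z_T}\le f^*+\epsilon/2$.

All the covariances are at most $9I$, so \eqref{eq:close} gives $\|\tilde z_T-z_T\|\le\epsilon/8$. With $\tau:=\epsilon/4$, we can therefore write
\[
(1-\tau)\tilde z_T+\tau a=(1-\tau)z_T+\tau a'\quad\text{for some }a'\in\B_{1/2}(a)\subset E.
\]
This point lies in $E$, and its last coordinate is at most $f^*+\epsilon/2+2\tau=f^*+\epsilon$. Its first $n$ coordinates form the output, which is thus an $\epsilon$-minimizer.

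\textbf{\underline{Step 4: The cost.}} Checking the test points takes $T\ell r$ evaluations, which is the first term of \eqref{eq:upper}. By Theorem \ref{thm:mem} and the bounds above, the remaining work consists of $\poly(n,L)$ membership tests for $E_R$ and the sets $E_{J_j}$. Each of these intersections involves at most $\sqrt r\poly(n,L)$ indices. So the remaining work takes $\sqrt rP$ evaluations for some $P=\poly(n,L)$, and $\sqrt rP\le r+P^2$. The count of arithmetic operations follows in the same way.
\end{proof}

\begin{cor}\label{cor:sets}
(Intersection, infeasibility and best approximation) Suppose each of the closed convex sets $K_1,\dots,K_r$ meets $\B$. With the number of projections given by \eqref{eq:upper}, each of the following can be done with probability at least $0.8$.
\begin{enumerate}
\item Find $x\in\B$ such that $\max_id(x,K_i)\le\min_{y\in\B}\max_id(y,K_i)+\epsilon$. Here $K$ may be empty. If $K$ meets $\B$, this solves \eqref{eq:SIP}.
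\item If $K$ meets $\B$, find a solution $x$ of \eqref{eq:SIP} with $\|x\|\le d(0,K)+\epsilon$.
\end{enumerate}
\end{cor}

\begin{proof}
One projection gives $d(x,K_i)$, and this distance is at most $2$ on $\B$. For (1), take $f_i=\frac12d(\cdot,K_i)$ and accuracy $\epsilon/2$. For (2), let $M:=1+4/\epsilon$, and take
\[
f_i(x)=\frac1M\Big[\|x\|+\frac2\epsilon d(x,K_i)\Big]
\]
and accuracy $\epsilon/M$. Comparing with $P_K(0)$, the output satisfies
\[
\|x\|+\frac2\epsilon\max_id(x,K_i)\le d(0,K)+\epsilon\le2,
\]
which gives both conclusions. In each case, $L$ changes by a bounded factor.
\end{proof}

\subsection{Very high accuracy}

When $L$ exceeds $\sqrt n$, Clarkson's method \cite{Cla95} is better. It is usually stated with exactly solved subproblems, so we include a proof for our model.

\begin{prop}\label{prop:clarkson}
(Clarkson's bound) With probability at least $0.8$, an $\epsilon$-minimizer of \eqref{eq:minimax} can be found with $O(rn)+\poly(n,L)$ evaluations.
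\end{prop}

\begin{proof}
Let $\tau:=\epsilon/4$ and $g_i:=\frac12f_i+\tau\|\cdot\|^2$. Let $x^*$ minimize $g:=\max_ig_i$ over $\B$, with value $g^*$. It suffices to find $x\in\B$ with $g(x)\le g^*+\tau$. By Helly's theorem, there is a set $I$ of at most $n+1$ indices such that $\min_\B\max_{i\in I}g_i=g^*$. Strong convexity gives
\begin{equation}\label{eq:growth}
\max_{i\in I}g_i(x)\ge g^*+\tau\|x-x^*\|^2\quad\text{for }x\in\B.
\end{equation}

Define the sets $E_i$ from the $g_i$. Draw $R$ as in Lemma \ref{lem:few}, and set $W=R$, $\zeta=1/(30(n+2))$ and $\theta=-d\zeta^{-1}\tau^{-3}c$. In each of $n+2$ rounds, draw $(x,s)$ from the exponential measure on $E_W$, with total variation error $\zeta$, and add to $W$ every $i$ with $(x,s)\notin E_i$. We apply Markov's inequality to Theorem \ref{thm:exp}(3) and to \eqref{eq:few}. With probability at least $0.9-3(n+2)\zeta=0.8$, every round has $s\le g^*+\tau^3$ and adds at most $\sqrt r\poly(n,L)$ indices.

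An index is added at most once, so some round adds no element of $I$. In that round, \eqref{eq:growth} gives $\|x-x^*\|\le\tau$. Then $(1-\tau)x\in(1-\tau)x^*+\tau\B$, so $g((1-\tau)x)\le g^*+\tau$. We evaluate $g((1-\tau)x)$ for each round and return the best point. The cost is $2(n+2)r+\sqrt r\poly(n,L)$, which has the stated form.
\end{proof}

\section{\label{sec:lower}Lower bounds for the Set Intersection Problem}

In this section, we show that the number of sweeps above cannot be reduced by more than logarithmic factors. We hide a chain of $N$ halfspaces among the $r$ sets, so that each halfspace can be noticed only after its predecessor has been found. Finding it then takes a constant fraction of a sweep. All the sets lie in a common body, which keeps the answers to the queries away from the later halfspaces.

\begin{thm}\label{thm:lower}
(Lower bound) Let $r\ge2$. Suppose that $\kappa$ and the integer $N$ satisfy
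\[
\sqrt{\frac{12\log(rn)}n}\le\kappa\le\frac1{24}\quad\text{and}\quad30\le N\le\frac1{4\kappa^2}.
\]
If $0<\epsilon<\frac18\kappa^{3/2}e^{-10\kappa N}$, then $\mathcal N(n,r,\epsilon)>rN/24$.
\end{thm}

We first describe the sets. Note that $N\le n/2$ and $\kappa\sqrt N\le1/2$. Let $v_1,\dots,v_N$ be orthonormal vectors in $\R^n$. For $0\le j\le N$, define
\[
\rho_j:=(1-\kappa)^j,\qquad z_j:=\sum_{l=1}^j\rho_{l-1}v_l,\qquad B_j:=\conv\bigcup_{l=0}^j\B_{\rho_l}(z_l).
\]
We shall use the identity
\begin{equation}\label{eq:geom}
\kappa\sum_{m=j+1}^l\rho_{m-1}=\rho_j-\rho_l\quad\text{for }j\le l.
\end{equation}
Let $y_0:=0$. For $1\le l\le N$, define the affine functions
\[
y_l(x):=\ip{v_l}x-\rho_{l-1}\quad\text{and}\quad h_l:=y_l-(1+6\kappa)y_{l-1}-6\kappa^2\sum_{m=1}^{l-1}y_m,
\]
and the halfspace $H_l:=\{x\mid h_l(x)\ge0\}$. Let $i_1,\dots,i_N\in\{1,\dots,r\}$ be such that $i_l$ has the same parity as $l$. Define
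\[
K_i^j:=B_j\cap\bigcap_{l\le j,\ i_l=i}H_l\quad\text{and}\quad K_i:=K_i^N.
\]
The truncated set $K_i^j$ depends only on $v_1,\dots,v_j$ and $i_1,\dots,i_j$. We have $h_l(z_j)=0$ for $l\le j$, so $z_j\in K_i^j$. In particular, $z_N\in K$.

\begin{lem}\label{lem:hide}
(Projections do not reveal the rest of the chain) Let $j<N$, $i\ne i_{j+1}$, $x\in\R^n$ and $p:=P_{K_i^j}(x)$. There are vectors $u$ and $w$ with $\|w\|\le1$, depending only on $x$, $i$, $v_1,\dots,v_j$ and $i_1,\dots,i_j$, such that $p=P_{K_i}(x)$ whenever
\begin{equation}\label{eq:orth}
|\ip u{v_m}|\le\kappa\|u\|\quad\text{and}\quad|\ip w{v_m}|\le\kappa\quad\text{for all }m>j.
\end{equation}
\end{lem}

\begin{proof}
Let $D$ be the intersection of the halfspaces in the definition of $K_i^j$. It contains the interior point $z_j$ of $B_j$. By the sum rule for normal cones \cite[Theorem 23.8]{Roc70}, we can write $x-p=u+u'$ with $u\in N_{B_j}(p)$ and $u'\in N_D(p)$. Since $p\in B_j$, we can also write
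\[
p=\sum_{k=0}^j\lambda_k(z_k+\rho_kw),\quad\text{where }\lambda_k\ge0,\ \sum_{k=0}^j\lambda_k=1\text{ and }\|w\|\le1.
\]
Suppose \eqref{eq:orth} holds.

\textbf{\underline{Claim 1: $p\in K_i$.}} As $B_j\subset B_N$ and $i\ne i_{j+1}$, we only need $p\in H_l$ for $l\ge j+2$. Let $k\le j$. Then $y_m(z_k)$ equals $0$ for $m\le k$ and $-\rho_{m-1}$ for $m>k$. By \eqref{eq:geom},
\[
h_l(z_k)=7\kappa\rho_{l-2}+6\kappa(\rho_k-\rho_{l-1})\ge6\kappa\rho_k.
\]
Since $l-1>j$, \eqref{eq:orth} gives
\[
|\ip{\nabla h_l}w|\le\kappa+(1+6\kappa)\kappa+6\kappa^2\sqrt N\le6\kappa.
\]
So $h_l(z_k+\rho_kw)\ge0$ for all $k\le j$, and hence $h_l(p)\ge0$.

\textbf{\underline{Claim 2: $u\in N_{B_N}(p)$.}} For $l>j$, \eqref{eq:orth} and \eqref{eq:geom} give
\begin{align*}
\ip u{z_l}+\rho_l\|u\|&\le\ip u{z_j}+\Big(\kappa\sum_{m=j+1}^l\rho_{m-1}+\rho_l\Big)\|u\|\\
&=\ip u{z_j}+\rho_j\|u\|\le\ip up.
\end{align*}
So $\ip u\cdot\le\ip up$ on each of the balls that generate $B_N$.

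Since $K_i\subset B_N\cap D$, the two claims give $x-p\in N_{K_i}(p)$, as required.
\end{proof}

\begin{lem}\label{lem:sol}
(Solutions depend on the whole chain) Let $0<\epsilon'<\frac\kappa4e^{-10\kappa N}$. If $d(x,K_i)\le\epsilon'$ for all $i$, then $\ip{v_l}x>0$ for $l=1,\dots,N$.
\end{lem}

\begin{proof}
Since $K_{i_l}\subset H_l$ and $\|\nabla h_l\|\le4$, we have $h_l(x)\ge-4\epsilon'$. Let $Y_l:=4\epsilon'\kappa^{-1}(1+8\kappa)^l$. We show by induction that $y_l(x)\ge-Y_l$. This holds for $l=0$. Since $\kappa\le1/24$,
\[
6\kappa^2\sum_{m=1}^{l-1}Y_m\le\tfrac34\kappa(1+8\kappa)Y_{l-1}\le\kappa Y_{l-1}.
\]
Also $4\epsilon'\le\kappa Y_{l-1}$. So the induction hypothesis gives $y_l(x)\ge-(1+6\kappa+\kappa+\kappa)Y_{l-1}=-Y_l$. Finally,
\[
Y_l\le4\epsilon'\kappa^{-1}e^{8\kappa N}<e^{-2\kappa N}\le\rho_{l-1},
\]
so $\ip{v_l}x=y_l(x)+\rho_{l-1}>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
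We have $\|z_l\|^2\le1/\kappa$, so all the sets lie in the ball of radius $2\kappa^{-1/2}$ about the origin. After rescaling, an algorithm for \eqref{eq:SIP} solves our instances with accuracy $\epsilon':=2\kappa^{-1/2}\epsilon<\frac\kappa4e^{-10\kappa N}$. Suppose that it makes at most $rN/24$ queries.

Let $(v_1,\dots,v_N)$ be a uniformly random orthonormal frame. Let each $i_l$ be uniform among the indices of the correct parity, with all choices independent. We show that the algorithm succeeds with probability less than $2/3$. By conditioning on its random choices, we may assume that it is deterministic.

\textbf{\underline{Step 1: A simulated oracle.}} We keep a counter $j$, initially $0$. On the query $(i,x)$, we first increase $j$ by $1$ if $j<N$ and $i=i_{j+1}$, and then answer $P_{K_i^j}(x)$. By parity, whenever an answer is given, either $j=N$ or $i\ne i_{j+1}$.

As long as the counter is at most $j$, the simulated run does not depend on $v_{j+1},\dots,v_N$. Consider any given query, and condition on all the indices $i_l$, on the value $j$ of the counter when it is answered, and on $v_1,\dots,v_j$. Then the vectors $u$ and $w$ of Lemma \ref{lem:hide} are fixed, while $(v_{j+1},\dots,v_N)$ is a uniformly random orthonormal frame in a subspace of dimension $n-j\ge n/2$.

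By the standard bound on spherical caps \cite[Lemma 2.2]{Bal97}, each inequality in \eqref{eq:orth} fails with probability at most $2e^{-n\kappa^2/4}\le2(rn)^{-3}$. There are at most $rn$ queries, and at most $2n$ inequalities for each. So the simulated run agrees with the true run, except with probability at most $1/n$.

\textbf{\underline{Step 2: The counter advances slowly.}} Let $r':=\lfloor r/2\rfloor\ge r/3$. Stage $j$ consists of the queries submitted while the counter equals $j$. Call it \emph{short} if it begins and then ends with an increase of the counter within $r'/2$ queries, and \emph{long} otherwise.

Until stage $j$ ends, the answers do not depend on $i_{j+1}$, which is uniform on at least $r'$ indices. So, given the earlier stages, stage $j$ is short with probability at most $1/2$. The number of long stages among stages $0,\dots,N-4$ therefore dominates a binomial variable with parameters $N-3$ and $1/2$.

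There are at most $r'N/8$ queries in all. If the counter reaches $N-3$, then at most $N/4$ of these stages are long. By Chebyshev's inequality and $N\ge30$, this has probability at most $4(N-3)/(N-6)^2\le1/4$.

\textbf{\underline{Step 3: The output.}} Suppose that the simulated run ends with counter $j\le N-4$ and output $\hat x$. Under the conditioning of Step 1, $\hat x$ is fixed, and the law of $(v_{j+1},\dots,v_N)$ is invariant under changing the signs of any of these vectors. So the probability that $\ip{v_l}{\hat x}>0$ for all $l>j$ is at most $2^{-4}$. By Lemma \ref{lem:sol}, the true run succeeds with probability at most $1/n+1/4+1/16<2/3$.
\end{proof}

\begin{rem}
(Transversality does not help in the worst case) A projection onto $K_i+\frac\epsilon2\B$ can be computed from one projection onto $K_i$, and solving the SIP for these enlarged sets with accuracy $\epsilon/2$ solves \eqref{eq:SIP}. So the lower bound also holds, with accuracy $\epsilon/2$, for problems whose intersection contains a ball of radius $\epsilon/2$. Such problems satisfy the transversality condition under which \cite{Pan15} obtains superlinear convergence.
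\end{rem}

\section{\label{sec:main}Complexity of the Set Intersection Problem}

We now put the bounds together.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa_*:=\sqrt{12\log(rn)/n}$. If $c_0$ is small enough, then the choices of $\kappa$ and $N$ below satisfy $\kappa\le1/24$ and $30\le N\le1/(4\kappa^2)$.

\textbf{\underline{Case 1: $\epsilon\le1/n$.}} Here $L\le2\log(1/\epsilon)$, and $\epsilon^{-2/3}\ge\sqrt n\,\epsilon^{-1/6}\ge\frac16\sqrt n\log(1/\epsilon)$. So $\omega$ is within a factor $6$ of $\min\{\sqrt n\log(1/\epsilon),n\}$. If $\log(1/\epsilon)\le\sqrt n$, then $\log(nL)=O(\log n)$, and the upper bound follows from Corollary \ref{cor:sets}. Otherwise it follows from Proposition \ref{prop:clarkson}, applied to $f_i=\frac12d(\cdot,K_i)$.

For the lower bound, take
\[
\kappa=\kappa_*\quad\text{and}\quad N=\Big\lfloor\min\Big\{\frac1{4\kappa^2},\frac{\log(1/\epsilon)}{40\kappa}\Big\}\Big\rfloor.
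\]
Then $\kappa^{3/2}>8n^{-3/4}\ge8\epsilon^{3/4}$ and $e^{-10\kappa N}\ge\epsilon^{1/4}$, so Theorem \ref{thm:lower} applies. Moreover, $N$ is at least a constant times $\omega/\log(rn)$.

\textbf{\underline{Case 2: $\epsilon>1/n$.}} Corollary \ref{cor:sets} gives the upper bound $O(r\sqrt n\log^2n)+\poly(n)$. One projection gives the value and a subgradient of the $1$-Lipschitz function $d(\cdot,K_i)$. So the result of \cite{CJJS21} quoted in the introduction gives the upper bound $(r\epsilon^{-2/3}+\epsilon^{-8/3})\log^{O(1)}(rn)$, in which the second term contributes $\poly(n)$. Since $\omega\ge\min\{\epsilon^{-2/3},\sqrt n\}$, the better of the two bounds suffices.

For the lower bound, take $\kappa=\max\{\kappa_*,(9e^{10}\epsilon)^{2/3}\}$ and $N=\lfloor1/\kappa\rfloor$. Then $\frac18\kappa^{3/2}e^{-10\kappa N}>\epsilon$, so Theorem \ref{thm:lower} applies. Since $\omega\le\min\{\epsilon^{-2/3},\sqrt n\log n\}$, the number $N$ is at least a constant times $\omega/\log^{3/2}(rn)$.
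\end{proof}

\section{Conclusion}

When there are many sets, the worst case number of sweeps for the SIP passes through three regimes as the accuracy increases: $\epsilon^{-2/3}$, then $\sqrt n\log(1/\epsilon)$, and finally $n$. In the middle regime, it is optimal up to logarithmic factors to take the geometry from a small random sample of the sets, and to let random test points decide which other sets enter each step.

The additive polynomial in Theorem \ref{thm:main} comes from general purpose sampling algorithms. Its degree is large, and we make no claim that Algorithm \ref{alg:main} is practical. Our bounds do not match when $r$ is smaller than this polynomial. We also do not know whether a deterministic algorithm can reach accuracy $1/\poly(n)$ with about $\sqrt n$ sweeps.

\end{document}
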